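\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{settingE}{Setting (E)}
\newtheorem*{settingR}{Setting (R)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
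\newcommand{\mah}{\mathrm{m}}

\title{Word growth of endomorphisms of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20E36, 37P15, 11G50, 37H15}
\keywords{Growth of endomorphisms, undistorted linear group, representation variety, arithmetic degree, multiplicative ergodic theorem}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group with an undistorted linear representation, such as a virtually compact special group, a Coxeter group, or an Anosov group.
We show that there is an integer $D$ such that for any endomorphism $\phi$ of $G$ and any $g\in G$, the word length satisfies
\[
C^{-1}\lambda^n\leq 1+|\phi^n(g)|\leq Cn^{2D}\lambda^n,\qquad n\geq1,
\]
for some $C,\lambda\geq1$, where $\lambda$ takes finitely many values as $g$ varies.
Hence no element has intermediate growth.
We also prove a multiplicative ergodic theorem: under an integrable ergodic cocycle of automorphisms of $G$, almost surely every element has an exponential growth rate, taken from a fixed finite set.
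Both proofs compare word length with an intersection number on the representation variety.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns two kinds of dynamics on a group.

\begin{settingE}
Let $G$ be a group with a finite generating set $S$.
Let $\phi\colon G\to G$ be an endomorphism, not necessarily injective or surjective.
\end{settingE}

\begin{settingR}
Let $G$ be a group with a finite generating set $S$, and let $T$ be an ergodic measure-preserving transformation of a probability space $\Omega$.
Let $\omega\mapsto\phi_\omega\in\Aut(G)$ be a measurable map such that $\log(1+|\phi_\omega(a)|)$ is integrable for each $a\in S$.
Put $\Phi_n(\omega)\coloneqq\phi_{T^{n-1}\omega}\circ\dots\circ\phi_\omega$.
\end{settingR}

Here $|g|$ is the word length with respect to $S$.
We also use the \emph{stable length} $|g|_\infty\coloneqq\lim_m|g^m|/m$ and the \emph{conjugacy length} $\|g\|\coloneqq\min_h|hgh^{-1}|$.
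The basic problem is to determine for which groups these lengths must grow either at most polynomially or exponentially under iteration.

For automorphisms, this dichotomy follows from Thurston's theory \cite{Thu88} for surface groups and from train tracks \cite{BH92,Lev09} for free groups.
Coulon, Hilion, Horbez and Levitt \cite{CHHL} treated hyperbolic and toral relatively hyperbolic groups.
It fails for general finitely generated groups, by Coulon's examples \cite{Cou22}.
Beyond relative hyperbolicity, the closest earlier result is due to Fioravanti.

\begin{theorem}[{see \cite[Theorems~A and B]{Fio25}}]
Let $\phi$ be an automorphism of a virtually compact special group $G$.
Then $\sup_g\limsup_n\|\phi^n(g)\|^{1/n}$ is a weak Perron number, and $\phi$ grows at most polynomially if this number is $1$.
If $G$ is compact special and $\phi$ preserves its coarse median, then each sequence $\|\phi^n(g)\|$ is polynomially bounded or comparable to some $n^p\lambda^n$, with $\lambda$ in a finite set.
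\end{theorem}

These results rest on actions on trees and on splittings of $G$.
Our purpose is to solve the problem for all groups whose word length can be read from linear representations.
We use no splitting of $G$, and $\phi$ need not be invertible.

A \emph{valued field} means a field $K$ with an absolute value, archimedean or not.
For a representation $\rho\colon G\to\GL_N(K)$, put
\[
\ell_\rho(g)\coloneqq\log^+\max_{i,j}\bigl\{|\rho(g)_{ij}|,\,|\rho(g^{-1})_{ij}|\bigr\}.
\]

\begin{definition}\label{def:undistorted}
The group $G$ is \emph{undistorted linear} if there are finitely many representations $\rho_i\colon G\to\GL_{N_i}(K_i)$ over valued fields, of any characteristics, and a constant $C$ such that
\begin{equation}\label{eq:undistorted}
|g|\leq C\Bigl(1+\sum_i\ell_{\rho_i}(g)\Bigr),\qquad g\in G.
\end{equation}
It is \emph{polynomially distorted linear} if $|g|$ is bounded by a fixed power of the right-hand side.
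In both cases we set $D\coloneqq\#S\sum_iN_i^2$.
\end{definition}

For a single representation over $\bR$, condition \eqref{eq:undistorted} says that $\rho$ is a quasi-isometric embedding.

\begin{theorem}\label{thm:main}
In Setting \textnormal{(E)}, the following hold.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item If $G$ is undistorted linear, then for every $g\in G$ there are $\lambda(g)\geq1$ and $C\geq1$ with
\begin{equation}\label{eq:main}
C^{-1}\lambda(g)^n\leq1+|\phi^n(g)|\leq Cn^{2D}\lambda(g)^n,\qquad n\geq1.
\end{equation}
The function $\lambda$ takes at most $D$ values greater than $1$.
The same assertions hold for the stable length, with a possibly different function $\lambda$.
\item If $G$ is polynomially distorted linear, then every sequence $|\phi^n(g)|$ grows either at most polynomially or at least exponentially.
\end{enumerate}
\end{theorem}

In Setting (R), Karlsson \cite{Kar14} described the top growth rate of curves under cocycles of mapping classes.
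Horbez \cite{Hor16} described the growth rates of conjugacy classes in a free group under independent random automorphisms.
Our second result gives the existence of all growth rates for all integrable ergodic cocycles, as Oseledets' theorem does for $G=\bZ^m$.
To our knowledge, it is new already for right-angled Artin groups.

\begin{theorem}\label{thm:random}
In Setting \textnormal{(R)}, suppose that $G$ is undistorted linear.
There is a finite set $\Xi\subset[0,\infty)$ such that for almost every $\omega$ and every $g\in G$, the limits
\[
\lim_{n\to\infty}\frac1n\log\bigl(1+|\Phi_n(\omega)(g)|\bigr)
\quad\text{and}\quad
\lim_{n\to\infty}\frac1n\log\bigl(1+|\Phi_n(\omega)(g)|_\infty\bigr)
\]
exist and belong to $\Xi$.
\end{theorem}

\begin{corollary}\label{cor:examples}
Theorems~\ref{thm:main}(1) and \ref{thm:random} apply to virtually compact special groups, finitely generated Coxeter groups, groups with an Anosov representation, and undistorted subgroups of finite products of these.
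For compact special groups and Coxeter groups, they also hold for the conjugacy length.
\end{corollary}

In this generality \eqref{eq:main} cannot be sharpened to an exact order $n^p\lambda^n$, and linearity alone does not exclude exotic growth; see Remark~\ref{rmk:sharp}.
We do not address whether the numbers $\lambda(g)$ are algebraic.

The proofs take place on the representation scheme $\Hom(G,\GL_N)$.
Hadari \cite{Had11} showed that the dilatation of a mapping class can be recovered from the algebraic entropy of its action on character varieties.
We need a comparison of this kind for each individual element, and up to a constant factor.
The entries of the matrix of $g$ are functions on the representation scheme, so they give elements of the finitely generated function fields of its subvarieties.
An element $x$ of such a field has a \emph{size} $s(x)\geq1$, which measures the degree and the height of its minimal polynomial; see \S\ref{subsec:size}.
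For an undistorted linear group, these sizes control $|g|$ from both sides.
Our theorems are thereby reduced to two statements about fields.

\begin{theorem}\label{thm:field}
Let $L$ be a finitely generated field of transcendence degree $d$ over its prime field, and let $\sigma\colon L\to L$ be a field endomorphism.
For every $x\in L$ there is $\lambda(x)\geq1$ such that
\[
\lambda(x)^n\lesssim s(\sigma^nx)\lesssim n^{2d}\lambda(x)^n,\qquad n\geq1.
\]
The function $\lambda$ takes at most $d$ values greater than $1$.
\end{theorem}

\begin{theorem}\label{thm:field-random}
Let $L$ be a finitely generated field with transcendence basis $t_1,\dots,t_d$, and let $k$ be the algebraic closure of the prime field in $L$.
Let $(\Omega,T)$ be as in Setting \textnormal{(R)}, and let $\omega\mapsto\sigma_\omega\in\Aut(L/k)$ be measurable, with each $\log s(\sigma_\omega t_i)$ integrable.
Put $\Sigma_n(\omega)\coloneqq\sigma_{T^{n-1}\omega}\circ\dots\circ\sigma_\omega$.
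Then there is a finite set $\Xi$ such that for almost every $\omega$ and every $x\in L$, the sequence $\frac1n\log s(\Sigma_n(\omega)x)$ converges to an element of $\Xi$.
\end{theorem}

We deduce Theorem~\ref{thm:field} from the recent bounds of Hu \cite{Hu26} and Hu--Song \cite{HS26} for geometric and arithmetic degrees of iterates, applied to the subfield generated by the orbit of $x$.
Theorem~\ref{thm:field-random} comes from a three-term inequality, Lemma~\ref{lem:three-term}, which we derive from the reverse Khovanskii--Teissier inequalities of \cite{JL23,HS26}.
The use of such inequalities at a gap between exponents goes back to Xie \cite{Xie24}, who proved them for divisors under a single rational map.

\subsection*{Notations and Terminology}
We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of the varying integer or element, and $A\asymp B$ if $A\lesssim B\lesssim A$.
The \emph{prime ring} of a field is $\bZ$ or $\bF_p$, according to the characteristic.
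The word \emph{transcendental} refers to the prime field.
For adelic line bundles and their intersection numbers we follow \cite{YZ26}.

\section{Sizes and intersection numbers}\label{sec:size}

In this section $L$ is a finitely generated field with prime ring $\Lambda$ and algebraic closure $\overline L$.
Fix a transcendence basis $t=(t_1,\dots,t_d)$, and put $L_0\coloneqq\Frac\Lambda[t]$.

\subsection{Sizes}\label{subsec:size}
Let $P\in\Lambda[X_1,\dots,X_m]$ be nonzero.
If $\Lambda=\bZ$, let $\|P\|_1$ be the sum of the absolute values of its coefficients, and let $\mah(P)\geq0$ be the mean of $\log|P|$ on the unit torus.
If $\Lambda=\bF_p$, put $\|P\|_1=1$ and $\mah(P)=0$.
Define
\[
s(P)\coloneqq\mah(P)+\sum_i\deg_{X_i}P.
\]
Then $s(P)\geq0$ and $s(PQ)=s(P)+s(Q)$.
Mahler's inequalities \cite{Mah62} give $\mah(P)\leq\log\|P\|_1\leq s(P)$.
Hence, with constants depending only on $m$,
\begin{equation}\label{eq:size-naive}
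s(P)\asymp\deg P+\log\|P\|_1.
\end{equation}

For $x\in\overline L$, let $P_x\in\Lambda[t,Y]$ be the irreducible polynomial vanishing at $Y=x$; it is unique up to a unit.
The \emph{size} of $x$ is $s(x)=s_t(x)\coloneqq s(P_x)\geq1$.
For a finite set $E$, put $s(E)\coloneqq\max_{x\in E}s(x)$.
By Gauss's lemma, $P_x$ divides every $P\in\Lambda[t,Y]$ vanishing at $x$, so $s(x)\leq s(P)$ if $P\neq0$.
This is a version of the classical size of transcendence theory \cite{Lan66}.
We prove the properties that we need.

\begin{lemma}\label{lem:size}
Consider $Q\in\Lambda[X_1,\dots,X_m,Y]$, $x=(x_1,\dots,x_m)\in\overline L^m$ and $y\in\overline L$ such that $Q(x,Y)\neq0$ and $Q(x,y)=0$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item If $x\in L^m$ is fixed, then $s(y)\lesssim s(Q)$, uniformly in $Q$ and $y$.
\item If $Q$ is fixed and the $x_i$ have degree at most a fixed integer $e$ over $L_0$, then $s(y)\lesssim\max_is(x_i)$, uniformly in $x$ and $y$.
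\end{enumerate}
Moreover, $s_t\asymp s_{t'}$ on $L$ for any other transcendence basis $t'$ of $L$.
\end{lemma}

\begin{proof}
(1) In a basis of $L$ over $L_0$, multiplication by $x_i$ has a matrix $A_i/a$, where $A_i$ has entries in $\Lambda[t]$ and $0\neq a\in\Lambda[t]$.
Put
\[
P\coloneqq\det\bigl(a^{\deg Q}Q(A_1/a,\dots,A_m/a,Y)\bigr)\in\Lambda[t,Y].
\]
Up to a power of $a$, this is the norm of $Q(x,Y)$ from $L[Y]$ to $L_0[Y]$.
So it is nonzero and vanishes at $y$.
Both $\deg P$ and $\log\|P\|_1$ are $O(\deg Q+\log\|Q\|_1)$, and \eqref{eq:size-naive} applies.

(2) Suppose first that $Q$ is monic in $Y$.
Let $c_i\in\Lambda[t]$ be the leading coefficient of $P_{x_i}$, and put
\[
P\coloneqq(c_1\cdots c_m)^{e^m\deg Q}\prod_{x'}Q(x',Y),
\]
where each $x'_i$ runs over the roots of $P_{x_i}$ with multiplicity.
Then $P\neq0$ and $P(y)=0$.
By the theorem on symmetric functions, $P$ is a polynomial over $\Lambda$ in $Y$ and the coefficients of the $P_{x_i}$.
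This polynomial depends only on $Q$ and on the degrees of the $x_i$.
Thus $s(P)\lesssim\max_is(x_i)$ by \eqref{eq:size-naive}.

The monic case covers values of fixed polynomials, and $s(1/z)=s(z)$ for $z\neq0$.
In general, write $Q=\sum_jb_j(X)Y^j$, and let $l$ be maximal with $b_l(x)\neq0$.
The quotients $b_j(x)/b_l(x)$ have degree at most $e^m$ and size $\lesssim\max_is(x_i)$.
We conclude by applying the monic case to the generic monic polynomial of degree $l$.

For the last assertion, apply (1) with $x=t'$ and with $Q$ the irreducible polynomial of $y$ relative to $t'$.
Then exchange $t$ and $t'$.
\end{proof}

\begin{lemma}\label{lem:evaluation}
Let $R$ be a finitely generated ring with fraction field $L$.
Let $\ev\colon R\to K$ be a homomorphism to a valued field of the same characteristic.
Then $\log^+|\ev(x)|\lesssim s(x)$ for $x\in R$.
\end{lemma}

\begin{proof}
By Noether normalization and Lemma~\ref{lem:size}, we may assume that $t_i\in R$ and that every $x\in R$ is integral over $(\Frac\Lambda)[t]$.
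Then
\[
P_x=cY^e+\sum_{j<e}b_j(t)Y^j,\qquad c\in\Lambda\setminus\{0\},\quad e\leq[L:L_0].
\]
Hence $|\ev(x)|\leq\max\{1,|c|^{-1}\sum_j|b_j(\ev t)|\}$.
We have $\log^+|b_j(\ev t)|\lesssim s(x)$ by \eqref{eq:size-naive}.
In positive characteristic $|c|=1$.
In characteristic zero, Ostrowski's theorem gives $-\log|c|\lesssim\log\|P_x\|_1\leq s(x)$.
\end{proof}

\begin{lemma}\label{lem:powers}
If $x\in\overline L$ has degree at most $e$ over $L_0$, and $m\geq1$ is invertible in $L$, then $s(x)\leq e+e\,s(x^m)/m$.
\end{lemma}

\begin{proof}
Define $\Pi\in\Lambda[t,Y]$ by $\Pi(t,Y^m)=\prod_{\zeta^m=1}P_x(t,\zeta Y)$.
No prime element of $\Lambda[t]$ divides $\Pi$, since no factor of the product vanishes modulo a prime above it.
The roots of $\Pi$ are conjugates of $x^m$, and $\deg_Y\Pi\leq e$.
So $\Pi$ is a unit times $P_{x^m}^l$ with $l\leq e$.
The Mahler measure of $\Pi$ and its degrees in the $t_i$ are $m$ times those of $P_x$.
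Therefore $m(s(x)-e)\leq s(\Pi)\leq e\,s(x^m)$.
\end{proof}

\subsection{Sizes as intersection numbers}\label{subsec:intersection}
Assume that $d\geq1$, and let $k$ be the algebraic closure of the prime field in $L$.
It is a number field or a finite field.
A \emph{model} is a normal projective variety over $k$ with function field $L$.
Models are geometrically integral and geometrically normal, since $k$ is perfect and algebraically closed in $L$.
Put
\[
r\coloneqq\begin{cases}d+1,&\Lambda=\bZ,\\ d,&\Lambda=\bF_p.\end{cases}
\]

If $\Lambda=\bF_p$, let $M$ be the line bundle $\mathcal O(1)$ on $\bP^1$.
If $\Lambda=\bZ$, let $M$ be the nef adelic line bundle $\overline{\mathcal O(1)}+\overline E$.
Here $\overline{\mathcal O(1)}$ has the canonical metrics, which define the naive height, and $\overline E$ is the trivial bundle on $\Spec\bQ$ with its archimedean norm scaled to have arithmetic degree $1$.

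A transcendental $x\in L$ defines a morphism from a suitable model to $\bP^1$, and we put $\xi_x\coloneqq x^*M$.
The number $(\xi_{x_1}\cdots\xi_{x_r})\geq0$ may be computed on any model on which all the $x_i$ are morphisms.
Let $\cN$ be the cone of formal nonnegative real combinations of the $\xi_x$, and extend this product multilinearly.
A field endomorphism $\sigma$ acts on $\cN$ by $\sigma\xi_x\coloneqq\xi_{\sigma x}$.
The group $\Aut(L/k)$ preserves the product.
Finally, put
\[
\eta\coloneqq\xi_{t_1}+\dots+\xi_{t_d}.
\]
In characteristic zero, the next lemma identifies the size with a Moriwaki height \cite{Mor00}, up to constants.

\begin{lemma}\label{lem:realization}
For transcendental $x\in L$, we have $(\xi_x\cdot\eta^{r-1})\asymp s(x)$.
In particular, $(\eta^r)>0$.
\end{lemma}

\begin{proof}
Write $P=P_x$, and let $Z\subset(\bP^1)^{d+1}$ be the hypersurface over the prime field defined by $P$.
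The map $(t,x)$ sends a model onto $Z$, with degree between $1$ and $[L:L_0]$.
By the projection formula, it suffices to estimate the corresponding intersection number on $Z$.
Let $A$ be the sum of the pullbacks of $\mathcal O(1)$ from the first $d$ factors, and let $B$ be its pullback from the last factor.
Then
\[
(A^{d-1}\cdot B\cdot Z)=(d-1)!\sum_i\deg_{t_i}P,\qquad (A^d\cdot Z)=d!\deg_YP.
\]
Since $\sum_i\deg_{t_i}P\geq1$ and $\deg_YP\leq[L:L_0]$, this settles the case $\Lambda=\bF_p$.

Suppose that $\Lambda=\bZ$, and give $A$ and $B$ their canonical metrics.
All top arithmetic intersection numbers of canonically metrized bundles on $(\bP^1)^{d+1}$ vanish, as one sees by pulling back under the squaring map.
The measure $c_1(\overline A)^dc_1(\overline B)$ is $d!$ times the Haar probability measure of the unit torus at infinity.
At a finite prime it is $d!$ times the Dirac mass at the Gauss point, where $P$ has norm $1$.
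So the induction formula \cite[Th\'eor\`eme~4.1]{CLT09} gives $(\overline A^d\cdot\overline B\cdot Z)=d!\,\mah(P)$.
Consequently,
\[
\bigl((\overline A+d\overline E)^d\cdot(\overline B+\overline E)\cdot Z\bigr)
=d!\Bigl(\mah(P)+\deg_YP+d\sum_i\deg_{t_i}P\Bigr)\asymp s(x).\qedhere
\]
\end{proof}

We shall use the following two results.
The first is \cite[Theorem~2.5]{HS26} for nef adelic $\bQ$-line bundles and \cite[Theorem~3.5]{JL23} for nef divisors.
We have enlarged the constant and passed to real coefficients by continuity.

\begin{theorem}[Reverse Khovanskii--Teissier inequality]\label{thm:rKT}
Put $C_0\coloneqq2^{r^2}$.
For $\nu,\nu_1,\dots,\nu_r\in\cN$ and $0\leq j\leq r$,
\[
(\nu^r)(\nu_1\cdots\nu_r)\leq C_0\,(\nu_1\cdots\nu_j\cdot\nu^{r-j})\,(\nu^j\cdot\nu_{j+1}\cdots\nu_r).
\]
\end{theorem}

\begin{theorem}[{see \cite[Theorem~1.1]{Hu26} and \cite[Theorem~1.3]{HS26}}]\label{thm:degrees}
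Let $f$ be a dominant rational self-map of a normal, geometrically integral, projective variety of dimension $d\geq1$.
Define $\delta_n$, on the normalized graph of $f^n$, in one of two ways:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item over an algebraically closed field, $\delta_n=((f^n)^*H\cdot H^{d-1})$ with $H$ ample;
\item over a number field, $\delta_n=((f^n)^*\overline H\cdot\overline H^{d})$ with $\overline H$ a nef and big adelic line bundle.
\end{enumerate}
Then $\mu\coloneqq\lim_n\delta_n^{1/n}$ exists, and $\mu^n\lesssim\delta_n\lesssim n^{2d}\mu^n$ for $n\geq1$.
\end{theorem}

\section{Growth of sizes under field endomorphisms}\label{sec:fields}

\subsection{Iterates of one endomorphism}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
If $x$ is algebraic over the prime field, then $s(\sigma^nx)$ is constant, and we take $\lambda(x)=1$.
Suppose that $x$ is transcendental.
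The subfield $L'$ generated by $x,\sigma x,\sigma^2x,\dots$ is finitely generated and is mapped into itself by $\sigma$.
Let $d'$ be maximal such that $x,\dots,\sigma^{d'-1}x$ are algebraically independent.
Then $\sigma^{d'}x$ is algebraic over these elements.
Applying powers of $\sigma$, we see that they form a transcendence basis of $L'$.
Completing it to a transcendence basis of $L$ does not change the sizes of elements of $L'$.
By Lemma~\ref{lem:size}, we may therefore assume that
\[
L=L',\qquad t_i=\sigma^{i-1}x\quad(1\leq i\leq d).
\]

The tuple $\sigma t$ is also a transcendence basis of $L$, and $s_{\sigma t}(\sigma y)=s_t(y)$.
Hence
\begin{equation}\label{eq:one-step}
s(\sigma y)\asymp s(y),\qquad y\in L.
\end{equation}
Together with Lemma~\ref{lem:realization}, this gives
\begin{equation}\label{eq:size-degree}
s(\sigma^nx)\asymp\sum_{i=1}^ds(\sigma^nt_i)\asymp(\sigma^n\eta\cdot\eta^{r-1}).
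\end{equation}

Let $X$ be the normalization of $(\bP^1_k)^d$ in $L$.
In positive characteristic, $\eta$ is an ample line bundle on $X$.
In characteristic zero, it is a nef adelic line bundle on $X$ with $(\eta^{d+1})>0$, so it is big by \cite[Theorem~5.2.2]{YZ26}.
Choose $q\geq1$ such that $\sigma^q$ is the identity on $k$.
Then $\sigma^q=f^*$ for a dominant rational self-map $f$ of $X$.
Theorem~\ref{thm:degrees}, applied over $\overline k$ when $k$ is finite, and \eqref{eq:size-degree} yield
\[
\mu^n\lesssim s(\sigma^{qn}x)\lesssim n^{2d}\mu^n.
\]
Here $\mu\geq1$ because $s\geq1$.
By \eqref{eq:one-step}, the required estimate holds with $\lambda(x)=\mu^{1/q}$.

Return now to the original field $L$, and suppose that $1<\lambda(x_1)<\dots<\lambda(x_m)$.
Then $x_1$ is transcendental.
If some $x_j$ were algebraic over $x_1,\dots,x_{j-1}$, then Lemma~\ref{lem:size}(2) would give $s(\sigma^nx_j)\lesssim\max_{i<j}s(\sigma^nx_i)$, which is false.
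So the $x_j$ are algebraically independent, and $m\leq d$.
\end{proof}

\subsection{Cocycles of automorphisms}
We keep the hypotheses of Theorem~\ref{thm:field-random}, with $d\geq1$.
For $\xi,\xi'\in\cN$, write $\xi\preceq\xi'$ if
\[
(\xi\cdot\nu_2\cdots\nu_r)\leq(\xi'\cdot\nu_2\cdots\nu_r)\qquad\text{for all }\nu_2,\dots,\nu_r\in\cN.
\]
The case $j=1$ of Theorem~\ref{thm:rKT} says that
\begin{equation}\label{eq:siu}
\xi\preceq C_0\frac{(\xi\cdot\nu^{r-1})}{(\nu^r)}\,\nu\qquad\text{whenever }(\nu^r)>0.
\end{equation}
Put $\eta_n=\eta_n(\omega)\coloneqq\Sigma_n(\omega)^{-1}\eta$, so that $(\eta_n^r)=(\eta^r)$.

\begin{lemma}\label{lem:regular}
There are real numbers $\theta_0,\dots,\theta_r$ such that for almost every $\omega$ and every $j$,
\begin{equation}\label{eq:regular}
\log(\eta_m^j\cdot\eta_n^{r-j})=(n-m)\theta_j+o(n),
\end{equation}
uniformly for $0\leq m\leq n$.
\end{lemma}

\begin{proof}
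For $\sigma\in\Aut(L/k)$, put
\[
a_j(\sigma)\coloneqq\log\frac{C_0\,((\sigma\eta)^j\cdot\eta^{r-j})}{(\eta^r)}.
\]
Theorem~\ref{thm:rKT} with $\nu=\sigma\eta$ gives $a_j(\sigma\tau)\leq a_j(\sigma)+a_j(\tau)$.
Since $a_j(\sigma^{-1})=a_{r-j}(\sigma)$, it follows that $a_j+a_{r-j}\geq0$.
By \eqref{eq:siu} we have $\sigma\eta\preceq e^{a_1(\sigma)}\eta$, so $a_j\leq ja_1+\log C_0$.
The function $a_1(\sigma_\omega)$ is integrable by Lemma~\ref{lem:realization}.
Hence each $a_j(\sigma_\omega)$ is finite and integrable.

Fix $j$ and write $a(m,n)\coloneqq a_j(\Sigma_{n-m}(T^m\omega))$.
This differs from the left-hand side of \eqref{eq:regular} by a constant.
By Kingman's subadditive ergodic theorem, almost surely
\[
\frac{a(0,n)}n\longrightarrow\theta_j\coloneqq\inf_{l\geq1}\frac1l\int a(0,l).
\]
The number $\theta_j$ is finite because $a_j\geq-a_{r-j}$.
The inequality $a(m,n)\geq a(0,n)-a(0,m)$ gives the lower bound in \eqref{eq:regular}.

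For the upper bound, fix $l\geq1$ and put $\psi\coloneqq\max_{0\leq i\leq l}|a(0,i)|$.
Cut $[m,n]$ at the integers of one residue class modulo $l$, use subadditivity, and average over the classes.
This gives
\[
a(m,n)\leq\frac1l\sum_{i=m}^{n-1}a(i,i+l)+3\max_{0\leq i\leq n}\psi(T^i\omega).
\]
By Birkhoff's theorem, almost surely the last term is $o(n)$ and the first is $\frac{n-m}l\int a(0,l)+o(n)$, uniformly in $m$.
It remains to choose $l$ with $\frac1l\int a(0,l)$ arbitrarily close to $\theta_j$.
\end{proof}

Let $\Xi_0$ be the set of $\gamma\in\bR$ for which the maximum of $\theta_j-j\gamma$ over $0\leq j\leq r$ is attained more than once.
These are the break points of a convex piecewise linear function of $\gamma$, so $\#\Xi_0\leq r$.

\begin{lemma}\label{lem:three-term}
Fix $\omega$ satisfying \eqref{eq:regular}, a transcendental $x\in L$, and $\gamma\in\bR\setminus\Xi_0$.
Put
\[
v(n)\coloneqq\log(\xi_x\cdot\eta_n^{r-1})-\gamma n.
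\]
Then there is $\epsilon>0$ such that, uniformly for integers $b\in[2n,4n]$,
\begin{equation}\label{eq:three-term}
v(n)\leq\max\{v(0),v(b)\}-\epsilon n+o(n).
\end{equation}
\end{lemma}

\begin{proof}
Let $j$ be the unique index maximizing $\theta_j-j\gamma$.
Choose $\epsilon>0$ with
\begin{equation}\label{eq:gap}
\theta_i-i\gamma\leq\theta_j-j\gamma-\epsilon|i-j|,\qquad0\leq i\leq r.
\end{equation}
Put $\alpha\coloneqq e^{-\gamma n}\eta_0$ and $\beta\coloneqq e^{\gamma(b-n)}\eta_b$.
By \eqref{eq:regular}, for all $i$,
\begin{align}
\log(\alpha^i\cdot\eta_n^{r-i})&=n(\theta_i-i\gamma)+o(n),\label{eq:past}\\
\log(\eta_n^i\cdot\beta^{r-i})&=(b-n)(\theta_i-i\gamma+r\gamma)+o(n),\label{eq:future}\\
\log(\alpha^j\cdot\beta^{r-j})&=\log(\alpha^j\cdot\eta_n^{r-j})+\log(\eta_n^j\cdot\beta^{r-j})+o(n).\label{eq:transverse}
\end{align}
Put $w\coloneqq\max\{v(0),v(b)\}$, and define
\[
\xi\coloneqq C_0^{-1}(\eta^r)\,e^{-w-\gamma n}\xi_x,\qquad\nu\coloneqq\eta_n+e^{\epsilon n}\xi.
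\]
Applying \eqref{eq:siu} to $\eta_0$ and to $\eta_b$, we obtain $\xi\preceq\alpha$ and $\xi\preceq\beta$.
By \eqref{eq:gap} and \eqref{eq:past},
\[
(\alpha^j\cdot\nu^{r-j})\leq\sum_{l=0}^{r-j}\binom{r-j}le^{\epsilon nl}(\alpha^{j+l}\cdot\eta_n^{r-j-l})\leq e^{o(n)}(\alpha^j\cdot\eta_n^{r-j}).
\]
Since $b-n\geq n$, \eqref{eq:gap} and \eqref{eq:future} likewise give
\[
(\nu^j\cdot\beta^{r-j})\leq\sum_{l=0}^{j}\binom jle^{\epsilon nl}(\eta_n^{j-l}\cdot\beta^{r-j+l})\leq e^{o(n)}(\eta_n^j\cdot\beta^{r-j}).
\]
Theorem~\ref{thm:rKT} and \eqref{eq:transverse} now show that
\[
(\nu^r)\leq C_0\frac{(\alpha^j\cdot\nu^{r-j})(\nu^j\cdot\beta^{r-j})}{(\alpha^j\cdot\beta^{r-j})}\leq e^{o(n)}.
\]
On the other hand,
\[
(\nu^r)\geq e^{\epsilon n}(\xi\cdot\eta_n^{r-1})=C_0^{-1}(\eta^r)\,e^{\epsilon n+v(n)-w}.
\]
The last two inequalities give \eqref{eq:three-term}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field-random}]
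For $x\in k$ the limit is $0$.
This also settles the case $d=0$.
Fix $\omega$ satisfying \eqref{eq:regular} and a transcendental $x$.
By Lemma~\ref{lem:realization},
\[
u(n)\coloneqq\log(\xi_x\cdot\eta_n^{r-1})=\log s(\Sigma_n(\omega)x)+O(1).
\]
Thus $u$ is bounded below.
Also $u(n)=O(n)$, by \eqref{eq:siu} with $\nu=\eta_0$ and \eqref{eq:regular}.
So $I\coloneqq[\liminf u(n)/n,\limsup u(n)/n]$ is a compact interval.
We show that $I\subset\Xi_0$.

Let $\gamma\notin\Xi_0$, and take $v$ and $\epsilon$ from Lemma~\ref{lem:three-term}.
Choose $n_1\geq1$ such that for $n\geq n_1$, both $v(0)$ and the error term in \eqref{eq:three-term} are less than $\epsilon n/4$.
For such $n$,
\[
v(n)\geq-\epsilon n/2\quad\Longrightarrow\quad v(b)\geq\epsilon n/4\geq\epsilon b/16\ \text{ for all }b\in[2n,4n].
\]
Suppose that the hypothesis holds for one $n\geq n_1$.
Then $v(b)\geq\epsilon b/16$ for all $b\geq2n$: for $b>4n$, argue by induction and apply the implication to $\lfloor b/2\rfloor$.
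In this case $I$ lies strictly to the right of $\gamma$.
Otherwise $v(n)<-\epsilon n/2$ for all $n\geq n_1$, and $I$ lies strictly to the left of $\gamma$.

Hence $I$ is a single point of the finite set $\Xi_0$, and we may take $\Xi=\Xi_0\cup\{0\}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:random}}\label{sec:proof}

We first compare lengths in $G$ with sizes.
We then treat the two settings in turn, and finish with the examples.

\subsection{Word length and size}\label{subsec:comparison}
Let $\rho\colon G\to\GL_N(K)$ be a representation over a valued field with prime ring $\Lambda$.
Let $\cR$ be the coordinate ring of $\Hom(G,\GL_N)$ over $\Lambda$, and let $U\colon G\to\GL_N(\cR)$ be the universal representation.
The ring $\cR$ is generated by the entries of the matrices $U(a)^{\pm1}$ with $a\in S$, so it is noetherian.
The representation $\rho$ corresponds to a homomorphism $\ev_\rho\colon\cR\to K$.
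An endomorphism $\phi$ of $G$ induces a ring endomorphism $\sigma_\phi$ of $\cR$, and
\[
\sigma_\phi(U(g))=U(\phi(g)),\qquad\sigma_{\phi\circ\psi}=\sigma_\phi\circ\sigma_\psi,\qquad\ev_{\rho\circ\phi}=\ev_\rho\circ\sigma_\phi.
\]

Let $\mathfrak p\subset\ker\ev_\rho$ be a prime ideal, and put $R\coloneqq\cR/\mathfrak p$ and $L\coloneqq\Frac R$.
The field $L$ has prime ring $\Lambda$ and transcendence degree at most $N^2\#S$.
Let $E(g)\subset R$ be the set of entries of $U(g)$ and $U(g^{-1})$.
Let $E_\infty(g)\subset R$ be the set of coefficients of their characteristic polynomials.
Put $\ell_{\rho,\infty}(g)\coloneqq\limsup_m\ell_\rho(g^m)/m$.

\begin{lemma}\label{lem:comparison}
Uniformly for $g\in G$,
\[
\ell_\rho(g)\lesssim s(E(g))\lesssim1+|g|,\qquad
\ell_{\rho,\infty}(g)\lesssim s(E_\infty(g))\lesssim1+|g|_\infty.
\]
\end{lemma}

\begin{proof}
The first inequality is Lemma~\ref{lem:evaluation}.
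Every element of $E(g)$ is a polynomial in the entries of the $U(a)^{\pm1}$, of degree at most $|g|$ and norm at most $N^{|g|}$.
So the second inequality follows from Lemma~\ref{lem:size}(1).

By the Cayley--Hamilton theorem, the entries of $\rho(g)^{m}$ and of $\rho(g)^{-m}$ satisfy linear recurrences of order $N$ whose coefficients lie, up to sign, in $\ev_\rho(E_\infty(g))$.
Hence
\[
\ell_{\rho,\infty}(g)\leq\log N+\max_{x\in E_\infty(g)}\log^+|\ev_\rho(x)|\lesssim s(E_\infty(g)).
\]

For the last inequality, let $z\in\overline L$ be an eigenvalue of $U(g)^{\pm1}$.
Its degree over $L_0$ is at most $N[L:L_0]$.
Since $z^m$ is a root of $\det(Y-U(g^{\pm m}))$, Lemma~\ref{lem:size}(2) gives
\[
s(z^m)\lesssim s(E(g^m))\lesssim1+|g^m|,
\]
uniformly in $g$ and $m$.
Letting $m\to\infty$ in Lemma~\ref{lem:powers}, we get $s(z)\lesssim1+|g|_\infty$.
The elements of $E_\infty(g)$ are fixed polynomials in these eigenvalues, so Lemma~\ref{lem:size}(2) finishes the proof.
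\end{proof}

\subsection{The case of one endomorphism}
The next statement holds for every finitely generated group and every representation.

\begin{theorem}\label{thm:any-representation}
In Setting \textnormal{(E)}, let $\rho\colon G\to\GL_N(K)$ be a representation over a valued field, and put $D_\rho\coloneqq N^2\#S$.
For each $g\in G$ there is $\lambda_\rho(g)\geq1$ such that for $n\geq1$,
\[
\ell_\rho(\phi^n(g))\lesssim n^{2D_\rho}\lambda_\rho(g)^n
\qquad\text{and}\qquad
\lambda_\rho(g)^n\lesssim1+|\phi^n(g)|.
\]
The function $\lambda_\rho$ takes at most $D_\rho$ values greater than $1$.
The analogous statement holds for $\ell_{\rho,\infty}$ and $|\cdot|_\infty$.
\end{theorem}

\begin{proof}
Let $F$ be the self-map of $\Spec\cR$ induced by $\sigma_\phi$.
Put $\mathfrak p_n\coloneqq\ker\ev_{\rho\circ\phi^n}$, so that $F(\mathfrak p_n)=\mathfrak p_{n+1}$.
The closures of the sets $\{\mathfrak p_n:n\geq m\}$ decrease with $m$.
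They are therefore equal to a fixed closed set $Z$ for all $m$ at least some $n_0$.
Then $F(Z)$ is dense in $Z$, so $F$ permutes the finitely many generic points of $Z$.

Let $\mathfrak p$ be the generic point of a component of $Z$ containing $\mathfrak p_{n_0}$, and choose $q\geq1$ with $F^q(\mathfrak p)=\mathfrak p$.
This means that $(\sigma_\phi^q)^{-1}(\mathfrak p)=\mathfrak p$.
Thus $\sigma_\phi^q$ induces an injective endomorphism of $R=\cR/\mathfrak p$, and hence an endomorphism $\tau$ of $L=\Frac R$.
Since $\mathfrak p\subset\mathfrak p_{n_0}$, Lemma~\ref{lem:comparison} applies to $\mathfrak p$ and the representation $\rho\circ\phi^{n_0}$.

Fix $g$, and put
\[
E'\coloneqq\bigcup_{c=0}^{q-1}E(\phi^c(g)),\qquad
b_j\coloneqq s(\tau^jE')=\max_{0\leq c<q}s\bigl(E(\phi^{qj+c}(g))\bigr).
\]
Apply Theorem~\ref{thm:field} to $\tau$, and define $\lambda_\rho(g)$ by $\lambda_\rho(g)^q=\max_{x\in E'}\lambda(x)$.
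As $g$ varies, this takes at most $D_\rho$ values greater than $1$.
Moreover,
\[
\lambda_\rho(g)^{qj}\lesssim b_j\lesssim j^{2D_\rho}\lambda_\rho(g)^{qj},\qquad j\geq1.
\]
If $n=n_0+qj+c$ with $j\geq1$ and $0\leq c<q$, then $\ell_\rho(\phi^n(g))\lesssim b_j$ by Lemma~\ref{lem:comparison}.
This proves the first estimate, since only finitely many $n$ are omitted.
For the second, take $j=\lceil n/q\rceil$.
As $\phi$ is Lipschitz for the word length, Lemma~\ref{lem:comparison} gives
\[
b_j\lesssim1+\max_{0\leq c<q}|\phi^{qj+c}(g)|\lesssim1+|\phi^n(g)|.
\]
The map $\phi$ is also Lipschitz for the stable length.
So the same proof works with $E_\infty$ in place of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the $\rho_i$ be as in Definition~\ref{def:undistorted}, and put $\lambda(g)\coloneqq\max_i\lambda_{\rho_i}(g)$.
This function takes at most $\sum_iD_{\rho_i}=D$ values greater than $1$.
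By Theorem~\ref{thm:any-representation},
\[
\lambda(g)^n\lesssim1+|\phi^n(g)|,\qquad
1+\sum_i\ell_{\rho_i}(\phi^n(g))\lesssim n^{2D}\lambda(g)^n.
\]
Combined with \eqref{eq:undistorted}, these inequalities give \eqref{eq:main}.
Applying \eqref{eq:undistorted} to the powers of $g$, we also find
\begin{equation}\label{eq:undistorted-stable}
|g|_\infty\leq C\sum_i\ell_{\rho_i,\infty}(g).
\end{equation}
So the assertions about the stable length follow in the same way.

In (2), the growth is at least exponential if $\lambda(g)>1$.
If $\lambda(g)=1$, then $|\phi^n(g)|$ is bounded by a constant times a fixed power of $n^{2D}$.
\end{proof}

\subsection{The case of a cocycle}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
For each $\rho_i$, apply \S\ref{subsec:comparison} with a \emph{minimal} prime $\mathfrak p_i\subset\ker\ev_{\rho_i}$ of the corresponding ring $\cR_i$.
We obtain a field $L_i$, its field of constants $k_i$, and sets $E_i(g)$ and $E_{i,\infty}(g)$.
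By Lemma~\ref{lem:comparison}, \eqref{eq:undistorted} and \eqref{eq:undistorted-stable},
\begin{equation}\label{eq:length-size}
1+|g|\asymp\max_is(E_i(g)),\qquad1+|g|_\infty\asymp\max_is(E_{i,\infty}(g)).
\end{equation}
The group $\Aut(G)$ permutes the finitely many minimal primes of $\cR_i$.
Hence it has a subgroup $A_0$ of finite index which fixes every $\mathfrak p_i$ and acts trivially on every $k_i$.

Suppose first that all $\phi_\omega$ lie in $A_0$.
They define a cocycle in $\Aut(L_i/k_i)$ for each $i$.
Choose a transcendence basis of $L_i$ inside $\bigcup_{a\in S}E_i(a)$.
By Lemma~\ref{lem:comparison}, the integrability hypothesis of Theorem~\ref{thm:field-random} is satisfied.
We have $\Sigma_n(\omega)E_i(g)=E_i(\Phi_n(\omega)(g))$, and likewise for $E_{i,\infty}$.
By \eqref{eq:length-size}, each of the required limits exists and is the maximum of finitely many limits given by Theorem~\ref{thm:field-random}.
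This proves the theorem in this case.

In general, let $c_1=\mathrm{id},c_2,\dots,c_l$ represent the left cosets of $A_0$.
Write
\[
\phi_\omega\circ c_j=c_{j'}\circ\psi_{(\omega,j)},\qquad\psi_{(\omega,j)}\in A_0.
\]
The map $(\omega,j)\mapsto(T\omega,j')$ preserves the product probability measure on $\Omega\times\{1,\dots,l\}$.
Since $T$ is ergodic, the fibers of an invariant set have almost surely constant cardinality.
So this system has at most $l$ ergodic components.
The cocycle $\psi$ is integrable, and its products $\Psi_n$ satisfy $\Phi_n(\omega)=c_{j_n}\circ\Psi_n(\omega,1)$ for suitable indices $j_n$.
The finitely many $c_j$ change both lengths by bounded factors.
We conclude by applying the first case to each ergodic component.
\end{proof}

\subsection{Proof of Corollary \ref{cor:examples}}
We use the familiar one-parameter deformation of the Tits representation.

\begin{lemma}\label{lem:RACG}
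Every finitely generated right-angled Coxeter group is undistorted linear.
\end{lemma}

\begin{proof}
Let $S$ be the standard generating set.
For $a\in S$, let $S_a$ be the set of generators which do not commute with $a$.
Give $K=\bQ(t)$ the absolute value $e^{\deg}$.
Let $a$ act on $K^S$ by replacing the coordinate $v_a$ with
\[
-v_a+t\sum_{b\in S_a}v_b
\]
and fixing the other coordinates.
These maps are involutions and satisfy the commutation relations, so they define a representation $\rho$.

Start from $v=(1,\dots,1)$ and apply the letters of a shortest word for $g$ one at a time.
A central letter occurs at most once, and its coordinate affects no other.
We claim that each noncentral letter $a$ replaces $v_a$ with a polynomial of positive leading coefficient and of degree $1+\max_{b\in S_a}\deg v_b>\deg v_a$.
By induction, it suffices to check that $\deg v_a\leq\max_{b\in S_a}\deg v_b$ before this step.
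This is clear if $a$ has not yet occurred.
Otherwise, since the word is shortest, some $b\in S_a$ has occurred after the previous $a$, and then $\deg v_b>\deg v_a$.

The degrees of the final coordinates thus have sum at least $|g|-\#S$.
Hence $\ell_\rho(g)\geq|g|/\#S-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Condition \eqref{eq:undistorted} passes to finite products and to undistorted subgroups.
It also passes from a subgroup $H$ of finite index to the whole group.
Indeed, the restriction to $H$ of the representation induced from $\rho_i$ has $\rho_i$ as a direct summand, and every element is at bounded distance from $H$.

A right-angled Artin group has finite index in a right-angled Coxeter group \cite{DJ00}, so it is undistorted linear by Lemma~\ref{lem:RACG}.
A special cube complex with finitely many hyperplanes has a local isometry to the Salvetti complex of such an Artin group \cite{HW08}.
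This lifts to an isometric embedding of universal covers.
Therefore compact special groups are undistorted in right-angled Artin groups.
The same argument applies to a finite-index subgroup of a Coxeter group.
Such a subgroup can be chosen to act specially on the Niblo--Reeves complex \cite{HW10}, and the Cayley graph of the Coxeter group embeds isometrically in that complex \cite{NR03}.
Anosov representations are quasi-isometric embeddings \cite{GW12}.

Finally, compact special groups and Coxeter groups act properly and cocompactly on $\mathrm{CAT}(0)$ spaces.
Every element then attains its translation length, which equals its stable translation length \cite[Chapter~II.6]{BH99}.
By cocompactness, $1+\|g\|\asymp1+|g|_\infty$.
\end{proof}

\begin{remark}\label{rmk:sharp}
(1) The group $\langle a,b\mid bab^{-1}=a^2\rangle$ is undistorted linear, through its affine representation over $\bR$ and over $\bQ_2$.
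If $\phi$ is conjugation by $a$, then $\phi^n(b)=a^{-n}b$ has length comparable to $\log n$.
So the growth in \eqref{eq:main} need not be of the form $n^p\lambda^n$.

(2) Coulon's examples \cite{Cou22} come from the Rips construction, as subgroups of small cancellation groups.
The latter are linear by the work of Wise and Agol \cite{Wis04,Ago13}.
Thus conjugacy classes in a linear group can have intermediate growth when no bound on the distortion is imposed.

(3) Finitely generated Bestvina--Brady groups are at most quadratically distorted in right-angled Artin groups \cite{Tra17}.
Theorem~\ref{thm:main}(2) therefore applies to all their endomorphisms.
\end{remark}

\end{document}
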